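\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\std}{std}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\dts}{\mathrm{dots}}
\newcommand{\HC}{\mathcal H}
\newcommand{\DC}{\mathcal D}
\newcommand{\FC}{\mathcal F}
\newcommand{\LC}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\tG}{\widetilde\Gamma}
\newcommand{\un}{\underline}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}

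\begin{document}
\title{Soergel calculus for real reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Lusztig--Vogan category of a real reductive group consists of the semisimple $K$-equivariant complexes on the flag variety. It is a module over the Hecke category. We present this module by generators and relations, for every group and every block. The generators cross the walls of a hyperplane arrangement, and the relations live in codimension at most two. We also construct bases for all morphism spaces, and show that the relations can be computed from root data. This gives an algebraic model even for the blocks on which hypercohomology vanishes.
\end{abstract}
\maketitle

\section{Introduction}

A presentation of a category lets one compute in it and define functors out of it. The Hecke category has such a presentation \cite{EW}, and Elias and Ko \cite{EK} developed their theory of expressions for double cosets as a step towards one for $P\backslash G/P'$. In this paper we treat $K\backslash G/B$, where $K$ is a symmetric subgroup. The semisimple complexes on this space categorify the Lusztig--Vogan module \cite{LV}, which governs the characters of a real reductive group. We call them the \emph{Lusztig--Vogan category}, and we present all of it.

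\begin{notation}
Let $G$ be a connected complex reductive group, $\theta$ an involution, and $K$ a subgroup of finite index in $G^\theta$. Let $X$ be the variety of Borel subgroups, $(W,S)$ the Weyl group, and $\pos(B,B')\in W$ the relative position. Sheaves have coefficients in a field $\Bbbk$ of characteristic zero or greater than $3$. We write $\Hom$ for the sum of the morphism spaces of all degrees in an equivariant derived category. The Bott--Samelson object of a word $\un w$ is $\Theta_{\un w}$.
\end{notation}

\subsection{Cuspidal data: definition and examples}

Let $T$ be a $\theta$-stable maximal torus. A root $\beta$ is \emph{real} if $\theta\beta=-\beta$, \emph{imaginary} if $\theta\beta=\beta$, and \emph{complex} otherwise. Let $M=T\cap K$, with identity component $T_0$.

\begin{defn}
A \emph{cuspidal datum} consists of such a torus $T$, a positive system for its real roots, and a character $\chi\colon M/T_0\to\{\pm1\}$ with $\chi(\beta^\vee(-1))=-1$ for each simple real root $\beta$.
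\end{defn}

Fix a cuspidal datum. The non-real roots cut $V=X_*(T_0)\otimes\mathbb R$ into \emph{chambers}. A chamber $x$ determines a Borel subgroup $B_x\supset T$, whose roots are the positive real roots and the roots positive on $x$. Its real simple roots give a subset $I_x\subset S$. The character $\chi$ defines a local system $\LC_x$ on $O_x=K\cdot B_x$, whose extension by zero we call $c_x$.

Put $p(x,z)=\pos(B_x,B_z)$. A \emph{crossing} $\omega=(x,x')$ is an ordered pair of adjacent chambers. We write $\Theta_\omega$ for the Bott--Samelson object of a reduced word for $p(x,x')$, choosing one word for each element of $W$.

Let $N\subset N_K(T)$ be the stabilizer of the datum. Put $\Gamma=N/M$ and $\tG=N/\ker\chi$. The finite group $\Gamma$ acts freely on the chambers. It also acts on $\Lambda=\operatorname{Sym}(X^*(T_0)\otimes\Bbbk)$.

\begin{ex}
The group $SL_2(\mathbb R)$ has two cuspidal data up to conjugacy. For the split torus $V=0$, and the only relation is $c*\Theta_s=0$. The compact torus gives two objects $c_\pm$ and two generators $A_\pm\colon c_\pm*\Theta_s\to c_\mp$. They commute with polynomials and vanish on a dot. Their composite is $(\text{two dots})-\alpha_s(\text{cap})$.
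\end{ex}

\begin{ex}
For $Sp_4(\mathbb R)$, take a torus whose only positive real root is long. Then $\Lambda=\Bbbk[\alpha]$, where $\alpha$ is the restriction of a short root. There are two chambers, $\Gamma=1$, and $I_\pm=\{t\}$. The generators are $A_\pm\colon c_\pm*\Theta_{sts}\to c_\mp$. They commute with $\Lambda$ and vanish on each of the three dots, and
\[ c_\pm*\Theta_t=0,\qquad A_\mp A_\pm=-\alpha^{-2}\,\ev\otimes\ev. \]
Here $\ev\otimes\ev\colon\Theta_{sts}*\Theta_{sts}\to\one$ is a morphism in the Hecke category, see \S\ref{ss:hecke}. It becomes divisible by $\alpha^2$ once $c_\pm*\Theta_t$ is killed.
\end{ex}

\subsection{Presenting the Lusztig--Vogan category}

Let $\DC$ be the right module over the Hecke category generated by objects $c_x$ and morphisms
\begin{equation}\label{gens}
f\colon c_x\to c_x\ \ (f\in\Lambda),\qquad n\colon c_x\to c_{nx}\ \ (n\in\tG),\qquad A_\omega\colon c_x*\Theta_\omega\to c_{x'},
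\end{equation}
subject to the relations \eqref{rels}. Its morphisms are Soergel graphs in a half-plane. The boundary is labeled by chambers, and it absorbs a bundle of strands at each crossing.

\begin{thm}\label{main}
For each cuspidal datum there is a fully faithful functor $\DC\to D^b_K(X)$ of modules over the Hecke category. If $\Bbbk$ has characteristic zero, the following also hold.
\begin{enumerate}
\item The Lusztig--Vogan category is the direct sum, over the $K$-conjugacy classes of cuspidal data, of the graded additive Karoubi envelopes of the categories $\DC$.
\item The relations can be computed from the root datum of $(G,T)$ with its involution, the weights of $T_0$ on $\Lie K$, and the finite group $\tG$ with its action on $T$.
\end{enumerate}
\end{thm}

Theorem \ref{basis} gives bases for the morphism spaces.

\begin{rem}
The result has three limitations. We only consider untwisted sheaves, which correspond to trivial infinitesimal character. The lower terms in the quadratic and braid relations come from a finite triangular computation, not from a closed formula. In positive characteristic, when $T$ has real roots, that computation needs one geometrically defined term for each wall.
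\end{rem}

\subsection{Relationship to earlier work}

Larson and Romanov \cite{LR} use hypercohomology to identify the block of the trivial representation with a category of bimodules, for connected $K$. Bezrukavnikov and Vilonen \cite{BV} prove an equivalent theorem, and allow disconnected $K$. As noted in \cite[\S1.3]{LR}, this method does not reach the whole Lusztig--Vogan category, because hypercohomology can vanish on a block. It vanishes in the example of $Sp_4(\mathbb R)$ above.

Even for the trivial block we know of no earlier presentation in general. The bimodules in equal rank two are studied in \cite{DRZ}, and we recall that V.~Zhang worked out a diagrammatic calculus for $SL_2(\mathbb R)$ in a thesis.

Several of our ingredients have precedents. Strands ending on a boundary appear in the spherical categories of Elias \cite{El} and Fell \cite{Fe}. The relation $c*\Theta_s=0$ defines the antispherical category of Libedinsky and Williamson \cite{LW2}. Cuspidal sheaves on symmetric varieties go back to \cite{LV,MS}. Our localization follows the pattern of \cite{KK,Abe}, and of Lusztig's treatment of graded Hecke algebras \cite{Lu}.

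\begin{rem}
The double coset $W_{I_x}p(x,z)W_{I_z}$ has full redundancy in the sense of \cite{EK}. A crossing gives the expression $[[I_x\subset J\supset I_{x'}]]$, where $J$ is the type of the parabolic subgroup attached to the wall. A minimal gallery gives a reduced expression. The main geometric point of this paper, Proposition \ref{cell}, is that no other double coset contributes to morphisms between cuspidal sheaves.
\end{rem}

\subsection{Outline of paper}

Section \ref{s:basics} collects known facts. In \S\ref{s:morphisms} we construct the generators and the basis. In \S\ref{s:relations} we state the relations and prove that they suffice. In \S\ref{s:corrections} we compute the terms which enter the relations, and finish the proof of Theorem \ref{main}.

\section{The Hecke category and cuspidal sheaves}\label{s:basics}

\subsection{The Hecke category}\label{ss:hecke}

Let $Y_w\subset X\times X$ be the $G$-orbit of pairs in position $w$. Let $\Delta_w$ and $\nabla_w$ be the $!$- and $*$-extensions of its constant sheaf. Put $\one=\Delta_1$, and let $\Theta_s$ be the constant sheaf on $\overline{Y_s}$. We place all of these in degree zero. Convolution makes $D^b_G(X\times X)$ monoidal and $D^b_K(X)$ a right module. Convolution with $\Theta_s$ is self-adjoint up to a shift.

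The \emph{Hecke category} $\HC$ is the full subcategory on the products $\Theta_{\un w}$. These are even complexes \cite{JMW}, so $\Hom(E,E')$ and $\Hom(E,\nabla_w)$ are even for $E,E'\in\HC$. Put $R=\End(\one)$. Up to a normalization of degrees, $\HC$ is the diagrammatic category of \cite{EW}, by \cite[Theorem 10.3.1]{RW}.

A morphism $E\to\nabla_w$ is a functional on the stalk of $E$ along $Y_w$. Suppose that $B,B',B''$ share a maximal torus, with successive positions $w,w'$. There is a restriction map
\[ (E*E')_{(B,B'')}\to E_{(B,B')}\otimes E'_{(B',B'')}. \]
Thus $\varphi\colon E\to\nabla_w$ and $\varphi'\colon E'\to\nabla_{w'}$ have a product $\varphi\otimes\varphi'\colon E*E'\to\nabla_{ww'}$. For Soergel bimodules this is the tensor product of maps to standard bimodules.

For a reduced word $\un w$, let $\ev\colon\Theta_{\un w}\to\nabla_w$ be restriction to the open orbit. Let $d_k$ be the \emph{dot} which creates the $k$th strand of $\Theta_{\un w}$. It is induced by the Gysin map $\one[-2]\to\Theta_s$. The next lemma is familiar from \cite{EW,LW1}.

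\begin{lem}\label{dots}
For $E\in\HC$ and $\un w$ reduced, the map $\ev\circ-\colon\Hom(E,\Theta_{\un w})\to\Hom(E,\nabla_w)$ is surjective. Its kernel is spanned by the morphisms which factor through some $d_k$.
\end{lem}

\begin{proof}
Write $\un w=\un vs$ and use induction. By adjunction, the map
\[ \Hom(E,\Theta_{\un v}*\Theta_s)\to\Hom(E,\nabla_v*\Theta_s) \]
is surjective, and its kernel comes from the dots on $\un v$. By evenness, the triangle $\nabla_v[-2]\to\nabla_v*\Theta_s\to\nabla_w$ gives a short exact sequence under $\Hom(E,-)$. Morphisms to $\nabla_v$ lift to $\Theta_{\un v}$, so the first term comes from the last dot.
\end{proof}

Let $I\subset S$, and let $w$ be minimal in $W_Iw$. The union of the orbits in $W_Iw$ is an affine space bundle over the union of those in $W_I$. Pullback along this bundle is an equivalence of equivariant categories. The $!$- and $*$-extensions of the pullback of $E'$ are $E'*\Delta_w$ and $E'*\nabla_w$. Write $E^w$ for the restriction of $E$ to $W_Iw$, extended by zero.

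\begin{lem}\label{parabolic}
For $E\in\HC$ we have $E^w\cong E_I^w*\Delta_w$, where $E^w_I$ is a direct sum of even shifts of Bott--Samelson objects for words in $I$.
\end{lem}

\begin{proof}
We pass from $E$ to $E*\Theta_s$. If $ws=tw$ with $t\in I$, then $(E*\Theta_s)^w_I=E^w_I*\Theta_t$. Otherwise $ws$ is also minimal in its coset, and $(E*\Theta_s)^w_I$ is an extension of even shifts of $E^w_I$ and $E^{ws}_I$. It splits by evenness.
\end{proof}

\subsection{Cuspidal sheaves}

We use the following facts from \cite{Sp,RS}. Every Borel subgroup $B$ contains a $\theta$-stable maximal torus $T$, unique up to conjugation by $K\cap B$. The group $K\cap B$ is the semidirect product of $T\cap K$ and a unipotent group. A $\theta$-stable parabolic subgroup has a closed $K$-orbit. An orbit in $X$ which is not open has an \emph{ascent}: an $s\in S$ whose lines through the orbit meet an orbit of larger dimension.

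For a chamber $x$, let $P_x\supset B_x$ be the parabolic subgroup of type $I_x$. It is defined by any cocharacter in $x$, so it is $\theta$-stable. The roots of its Levi subgroup are the real roots. Hence $B_x$ and $\theta B_x$ are opposite modulo the unipotent radical of $P_x$. The orbit $O_x$ is open in the preimage of the closed orbit $K\cdot P_x$.

\begin{lem}\label{cusp}
We have $c_x*\Theta_s=0$ for $s\in I_x$, and $c_x$ is also the $*$-extension of $\LC_x$. In characteristic zero, every simple equivariant perverse sheaf is a summand of a shift of some $c_x*E$, with $E\in\HC$, for some cuspidal datum.
\end{lem}

\begin{proof}
This is known \cite{LV,MS}, and we recall the argument. For $s\in I_x$, an $s$-line through $O_x$ meets it in a copy of $\mathbb C^\times$ on which $\LC_x$ has monodromy $-1$. So $\Theta_s$ kills the $!$-extension. By duality it kills the $*$-extension, hence also the cone $C$ of the map between them. If $C\ne0$, take an orbit of maximal dimension in its support. Working in the Levi subgroup, we find an ascent $s\in I_x$. Then $C$ has finite nonempty support on some $s$-line, contradicting $C*\Theta_s=0$.

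Now consider a simple perverse sheaf, given by a pair $B\supset T$ and a character $\chi$. Suppose that a simple root $\beta$ is complex with $\theta\beta<0$, or real with $\chi(\beta^\vee(-1))=1$. By \cite{LV}, the sheaf is then a summand of some $\FC*\Theta_s$, with $\FC$ semisimple of smaller support. Suppose there is no such root. Choose a cocharacter $\lambda$ vanishing on the real simple roots and positive on the other simple roots. Then $\lambda+\theta\lambda\in V$ has the same properties. So $B=B_x$ for a cuspidal datum.
\end{proof}

It follows that, for every $\FC\in D^b_K(X)$,
\begin{equation}\label{stalk}
\Hom(\FC,c_x)=\Hom_M(\FC_{B_x},\chi).
\end{equation}
In particular $\End(c_x)=\Lambda$. The ring $R$ acts on $c_x$ through the restriction map $\rho_x\colon R\to\Lambda$ determined by $B_x$.

An element $n\in N$ gives an isomorphism $c_x\to c_{nx}$, by $[k,v]\mapsto[kn^{-1},v]$ on $K\times_{K\cap B_x}\chi$. An element $m\in M$ acts by $\chi(m)$. Conversely, by the conjugacy of $\theta$-stable tori, two cuspidal sheaves are isomorphic only if their data and chambers are $K$-conjugate.

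\section{New descriptions of morphisms}\label{s:morphisms}

By adjunction it is enough to study the spaces $\Hom(c_x*E,c_y)$.

\begin{notation}
For $u\colon c_x*E\to c_y$ and $u'\colon c_y*E'\to c_z$, write $u'u$ for $u'\circ(u*E')$. For a morphism $\varphi$ with target $E$, write $u\circ\varphi$ for $u\circ(c_x*\varphi)$.
\end{notation}

\subsection{One Bruhat cell}

Let $e(x,z)\in\Lambda$ be the product, with multiplicity, of the weights of $T_0$ on $\Lie K$ which are negative on $x$ and positive on $z$. It is nonzero. Indeed, each factor is the restriction of a non-real root $\beta$, which pairs with $\beta^\vee+\theta\beta^\vee$ to give $1$, $2$, $3$ or $4$.

Let $\mathbb A_{x,z}=(K\cap B_z)\cdot B_x$. This is an affine space, and $e(x,z)$ is the product of its tangent weights at $B_x$.

\begin{prop}\label{cell}
Let $x$ and $y$ be chambers for possibly different cuspidal data, and let $w$ be minimal in $W_{I_x}w$. Then $\Hom(c_x*\Delta_w,c_y)=0$ unless $w=p(x,z)$ for a chamber $z$ of the first datum with $c_z\cong c_y$. The module $\Hom(c_x*\Delta_{p(x,z)},c_z)$ is free over $\Lambda$ on one even generator $a_{x,z}$, given by integration over $\mathbb A_{x,z}$.
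\end{prop}

\begin{proof}
First let $w$ be minimal in $W_{I_x}wW_{I_y}$. Take $(B,B')\in O_x\times O_y$ in position $w$. Let $P\supset B$ and $P'\supset B'$ be the parabolic subgroups of types $I_x$ and $I_y$, with unipotent radicals $U$ and $U'$. All four are $\theta$-stable. Minimality of $w$ gives
\begin{equation}\label{proj}
B=(P\cap B')U,\qquad B'=(P'\cap B)U'.
\end{equation}
The group $(P\cap P')U$ is $\theta$-stable and contains $B$. It equals $P$, since $B$ and $\theta B$ generate $P$. So $P\cap P'$ surjects onto $P/U$.

The preimage in $P\cap P'$ of the maximal torus $(B\cap\theta B)/U$ is connected, solvable and $\theta$-stable. It lies in $B\cap B'$ by \eqref{proj}. It has a $\theta$-stable maximal torus \cite[\S7]{St}, which is maximal in $G$. After conjugating by $K$ we may assume that this torus is $T$ and that $B=B_x$.

Both $P$ and $P'$ now have the Levi subgroup given by the real roots of $T$. By \eqref{proj}, $B$ and $B'$ have the same positive real roots. Since $B'\in O_y$, its non-real roots are those positive on some chamber $z$. Thus $B'=B_z$ and $w=p(x,z)$, and $w$ determines $z$.

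So the pairs $(B,B')$, if there are any, form the single $K$-orbit of $(B_x,B_z)$. Its fiber over $B_z$ is $\mathbb A_{x,z}$. The restriction of $c_x*\Delta_w$ to $O_y$ is therefore zero or $\LC_z[-2\dim\mathbb A_{x,z}]$. Now apply \eqref{stalk}.

In general $w=w'u$ with lengths adding, where $w'$ is minimal in the double coset and $u\in W_{I_y}$. Since $c_y*\Theta_s=0$ for $s\in I_y$, the morphism spaces for $w$ and $w'$ agree up to a shift. If they are nonzero, then $w'=p(x,z)$ conjugates $I_y$ to $I_x$. The double coset is then $W_{I_x}w'$, so $w=w'$.
\end{proof}

\subsection{Restriction to fixed points}

Let $E\in D^b_G(X\times X)$ and $\varphi\colon E\to\nabla_{p(x,z)}$. By \eqref{stalk}, the composite
\[ (c_x*E)_{B_z}\longrightarrow(c_x)_{B_x}\otimes E_{(B_x,B_z)}\xrightarrow{\ \varphi\ }\chi \]
defines a morphism $\br\varphi\colon c_x*E\to c_z$.

\begin{lem}\label{fixed}
The morphisms $\br\varphi$ are natural in $E$ and commute with $\Lambda$ and $\tG$. For $z=x$ we have $\br\varphi=c_x*\varphi$. Moreover
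\begin{equation}\label{mult}
\br{\varphi'}\br\varphi=\br{\varphi\otimes\varphi'}.
\end{equation}
The canonical map $\Delta_{p(x,z)}\to\nabla_{p(x,z)}$ gives $e(x,z)\,a_{x,z}$.
\end{lem}

\begin{proof}
The restriction $(\FC*E)_{B_z}\to\FC_{B_x}\otimes E_{(B_x,B_z)}$ is equivariant and natural in both variables. This gives all but the last claim. The last claim says that the Thom class of $\mathbb A_{x,z}$ restricts to the Euler class at the origin.
\end{proof}

Along a minimal gallery the lengths of the $p(x,z)$ add and the $e(x,z)$ multiply. Since $\Lambda$ is a domain, the lemma shows that the $a_{x,z}$ multiply too.

\subsection{The basis}

Let $p=p(x,z)$ and $E\in\HC$. Call a morphism $E\to\nabla_p$ \emph{negligible} if it is a sum of morphisms factoring through objects $\Theta_s*E'$, with $s\in I_x$ and $E'\in\HC$. Using the right action of $R$ and the map $\rho_z$, define
\[ N_{x,z}(E)=\Lambda\otimes_R\bigl(\Hom(E,\nabla_p)/\text{negligible morphisms}\bigr). \]

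Let $\un p$ be a reduced word for $p$. A morphism $A\colon c_x*\Theta_{\un p}\to c_z$ restricts on $c_x*\Delta_p$ to $\lambda a_{x,z}$ for some $\lambda\in\Lambda$. We call $\lambda$ its \emph{leading coefficient}. For $z\in\Gamma y$, choose $n_z\in\tG$ with $n_zz=y$.

\begin{prop}\label{filtration}
The modules $N_{x,z}(E)$ are free over $\Lambda$. There is a finite filtration of $\Hom(c_x*E,c_y)$ with
\[ F_l/F_{l-1}\cong\bigoplus_{z\in\Gamma y,\ \ell(p(x,z))=l}N_{x,z}(E). \]
If $A$ has leading coefficient $\lambda$ and $\varphi\colon E\to\Theta_{\un p}$, then $n_zA\circ\varphi$ lies in $F_{\ell(p)}$ and has image $\lambda\otimes(\ev\circ\varphi)$. There exists $A$ with leading coefficient $1$.

For chambers of non-conjugate data, $\Hom(c_x*E,c_y)=0$.
\end{prop}

\begin{proof}
Put $I=I_x$. Stratify $X\times X$ by the cosets $W_Iw$, and filter it by the length of the minimal element $w$. The graded pieces of $E$ are the $E^w$. By Lemmas \ref{parabolic} and \ref{cusp}, $c_x*E^w$ is a sum of even shifts of $c_x*\Delta_w$, one for each summand $\one$ of $E^w_I$. So $\Hom(c_x*E^w,c_y)$ is even and free by Proposition \ref{cell}, and the long exact sequences break up. This gives a filtration whose nonzero pieces have $w=p(x,z)$ with $c_z\cong c_y$. The last claim follows.

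Consider the piece at $p$, and use $n_z$ to replace $y$ by $z$. The orbit $Y_p$ is closed in its stratum, so $\Hom(E,\nabla_p)=\Hom(E^p,\Delta_p)=\Hom(E^p_I,\one)$. Composition with $a_{x,z}$ gives a surjection
\[ \Lambda\otimes_R\Hom(E,\nabla_p)\to\Hom(c_x*E^p,c_z). \]
It is natural in $E$, so it kills negligible morphisms.

Its kernel is spanned by the functionals on the nontrivial summands $\Theta_s*E'$ of $E^p_I$, where $s\in I$. Such a functional factors as $E\to\Theta_s*E'*\nabla_p\to\nabla_p$. The first arrow lifts to $\Theta_s*E'*\Theta_{\un p}$, by adjunction and Lemma \ref{dots}. So the functional is negligible, and the piece is $N_{x,z}(E)$.

Finally, $(\Theta_{\un p})^p=\Delta_p$, and the rest of $\Theta_{\un p}$ lies on strata of smaller length. The claims about $A$ follow from the case $E=\Theta_{\un p}$ and naturality.
\end{proof}

For each crossing $\omega$, choose $A_\omega$ with leading coefficient $1$. As $\Gamma$ acts freely on crossings, we can arrange that $nA_\omega=A_{n\omega}n$. For a gallery $g$, let $\Theta_g$ and $A_g$ be the products over its crossings. If $g$ is minimal, then its word is reduced and $A_g$ has leading coefficient $1$. Proposition \ref{filtration} and Lemma \ref{dots} now give the following.

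\begin{thm}\label{basis}
For each $z\in\Gamma y$, choose a minimal gallery $g_z$ from $x$ to $z$, and morphisms $\varphi_{z,i}\colon E\to\Theta_{g_z}$ lifting a basis of $N_{x,z}(E)$. Then the morphisms
\begin{equation}\label{leaves}
n_zA_{g_z}\circ\varphi_{z,i}
\end{equation}
form a $\Lambda$-basis of $\Hom(c_x*E,c_y)$.
\end{thm}

\subsection{Localization}

Let $Q$ be the fraction field of $\Lambda$. By naturality, $\br\varphi$ depends only on the class of $\varphi$ in $N_{x,z}(E)$. The leading coefficient of $\br\ev$ is $e(x,z)\neq0$. So Proposition \ref{filtration} has a second consequence.

\begin{cor}\label{local}
There is a direct sum decomposition
\[ Q\otimes_\Lambda\Hom(c_x*E,c_y)=\bigoplus_{z\in\Gamma y}n_z\br{Q\otimes_\Lambda N_{x,z}(E)}. \]
A morphism which has only a $z$-component lies in $n_z\br{e(x,z)^{-1}N_{x,z}(E)}$.
\end{cor}

\begin{proof}
The element \eqref{leaves} equals $n_z\br{e(x,z)^{-1}\,\ev\circ\varphi_{z,i}}$ plus terms with shorter $p(x,z')$. Both claims follow from this triangularity.
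\end{proof}

By Lemma \ref{fixed}, the right-hand side and its composition law involve only $\HC$, $\Lambda$ and $\tG$. We write $\std(u)$ for the expansion of a morphism $u$ in the basis \eqref{leaves}. It is computed from the components of $u$ by subtracting basis elements, longest first. The only further input needed is the localization of each $A_\omega$.

\section{Relating galleries}\label{s:relations}

\subsection{Crossing one wall}

Let $\omega=(x,x')$ cross the hyperplane $H$. Put $e=e(x,x')$, and let $\alpha\in\Lambda$ be the restriction of a non-real root vanishing on $H$.

A generic point of the wall defines a parabolic subgroup $P_\omega$. The only $B_z$ it contains are $B_x$ and $B_{x'}$. If $\sigma\in\Gamma$ sends $x$ to $x'$, then $\sigma$ normalizes $P_\omega$, and so it is the reflection in $H$. In this case we call $\omega$ \emph{reflecting} and choose a lift $n\in\tG$ of $\sigma$.

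\begin{lem}
There is an element $\eps_\omega\in N_{x,x}(\Theta_\omega)$ such that
\begin{equation}\label{Aformula}
A_\omega=e^{-1}\br\ev+\alpha^{-1}n\,\eps_\omega.
\end{equation}
The second term is absent if $\omega$ is not reflecting.
\end{lem}

\begin{proof}
The object $\Theta_\omega$ is supported on pairs in a common conjugate of $P_\omega$. So only the components $z=x,x'$ can occur, and $z=x$ only if $\omega$ is reflecting. Thus $\xi=A_\omega-e^{-1}\br\ev$ has only an $x$-component. Since $\sigma(\alpha)=-\alpha$, we have $\alpha A_\omega-A_\omega\alpha=2\alpha\xi$. So $\alpha\xi$ is a morphism, and Corollary \ref{local} applies.
\end{proof}

We call $\eps_\omega$ the \emph{correction term}.

\subsection{The relations}

We can now list the relations among the generators \eqref{gens}. First, $\Lambda$ and $\tG$ compose as in their crossed product, each $m\in M$ acts by $\chi(m)$, and
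\begin{subequations}\label{rels}
\begin{equation}\label{r0}
c_x*\Theta_s=0\ \ (s\in I_x),\qquad c_x*r=\rho_x(r)\ \ (r\in R),\qquad nA_\omega=A_{n\omega}n.
\end{equation}
Given these, the elements of $N_{x,x}(E)$ make sense in $\DC$.

For each crossing we impose the \emph{Leibniz}, \emph{dot} and \emph{quadratic} relations
\begin{gather}
A_\omega f=fA_\omega+\frac{\sigma(f)-f}{\alpha}\,n\,\eps_\omega,\label{leibniz}\\
A_\omega\circ d_k=-n\,\frac{\eps_\omega\circ d_k}{\alpha},\label{dot}\\
A_{\bar\omega}A_\omega=\std(A_{\bar\omega}A_\omega).\label{quad}
\end{gather}
Here $\bar\omega=(x',x)$. If $\omega$ is not reflecting, the terms with $\eps_\omega$ are omitted, and the right side of \eqref{quad} is $\ev\otimes\ev$ divided by $e(x,x')e(x',x)$.

Finally, take a chamber and one of its faces of codimension two. Let $g$ and $h$, in either order, be the two minimal galleries around that face to the opposite chamber. Choose $b\colon\Theta_g\to\Theta_h$ with $\ev\circ b=\ev$. The \emph{braid relation} is
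\begin{equation}\label{braid}
A_g=A_h\circ b+\std(A_g-A_h\circ b).
\end{equation}
\end{subequations}

These relations hold in $D^b_K(X)$. Indeed, \eqref{leibniz} and \eqref{dot} follow from \eqref{Aformula}. The division in \eqref{dot} is possible by Corollary \ref{local}, because the left side is a morphism. The last two relations hold by the definition of $\std$. So we have a functor $\DC\to D^b_K(X)$.

The \emph{length} of a product of generators is the number of strands it absorbs. The right side of \eqref{quad} involves only $z=x,x'$, so it is shorter than the left side. The difference $A_g-A_h\circ b$ has leading coefficient zero, so its expansion is shorter than $A_g$.

\subsection{Presentation theorem}

We need the analogue of Matsumoto's theorem for a real arrangement \cite{Sa,CM}. It says that two minimal galleries with the same ends are related by a sequence of \emph{braid moves} $g\leftrightarrow h$ around faces of codimension two.

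It follows that braid moves turn any non-minimal gallery into one containing some $\omega$ followed by $\bar\omega$. To see this, take the longest minimal initial segment. Replace it by a minimal gallery which ends by crossing the wall that is about to be recrossed.

\begin{thm}\label{presentation}
The functor $\DC\to D^b_K(X)$ is fully faithful.
\end{thm}

\begin{proof}
By adjunction and Theorem \ref{basis}, it suffices to show that the elements \eqref{leaves} span $\Hom_\DC(c_x*E,c_y)$ over $\Lambda$.

The interchange law lets us apply all morphisms of $\HC$ first. So this space is spanned by the elements $u\circ\varphi$, where $u$ is a product of generators and $\varphi$ is a morphism of $\HC$. We use induction on the length of $u$, and work modulo shorter terms.

By \eqref{r0} and \eqref{leibniz} we may assume that $u=fnA_g$, for a gallery $g$ from $x$ to some $z\in\Gamma y$. Then $n=\pm n_z$. By \eqref{braid} we may apply braid moves to $g$, at the cost of changing $\varphi$. If $g$ is not minimal, we create a backtrack and shorten $u$ by \eqref{quad}. If $g$ is minimal, we move it to $g_z$.

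It remains to show that $A_{g_z}\circ\varphi$, modulo shorter terms, depends only on the class of $\ev\circ\varphi$ in $N_{x,z}(E)$. If $\ev\circ\varphi=0$, then Lemma \ref{dots} writes $\varphi$ as a sum of morphisms factoring through dots, and \eqref{dot} shortens each term. If $\ev\circ\varphi$ is negligible, then by Lemma \ref{dots} it has another lift which factors through objects $\Theta_s*E'$ with $s\in I_x$. This lift gives zero by \eqref{r0}. Finally, $R$ acts through $\rho_z$, by \eqref{r0} and the interchange law.
\end{proof}

In characteristic zero the objects $c_x*E$ are semisimple, by the decomposition theorem. So Theorem \ref{main}(1) follows from Theorem \ref{presentation}, Lemma \ref{cusp} and the last claim of Proposition \ref{filtration}.

\section{The correction terms}\label{s:corrections}

\subsection{Tori without real roots}

Suppose that $T$ has no real roots, so that $T_0$ is a maximal torus of $K$. This includes the block of the trivial representation. Let $\dts\colon\Theta_\omega\to\one$ end each strand in a dot.

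\begin{prop}
If no root of $K$ vanishes on $H$, one can take $A_\omega=\br\ev$. Otherwise $e$ is a root of $K$. For $n$ in the corresponding subgroup of rank one, one can take
\[ A_\omega=e^{-1}\bigl(\br\ev-n\,\dts\bigr). \]
\end{prop}

\begin{proof}
In the first case $e=1$. In the second, the orbit of $B_x$ under the subgroup of rank one is the projective line $\mathbb A_{x,x'}\cup\{B_{x'}\}$. The local system $\LC_x$ is constant on it, and parallel transport between the two poles agrees with $n$.

Take the strict transform of this line in the Bott--Samelson variety of sequences ending at $B_{x'}$. Integration over it gives a morphism with leading coefficient $1$. By the localization formula, this morphism is $e^{-1}(\br\ev-n\psi)$, where $\psi$ is restriction to a fixed point over $B_{x'}$. Restrictions to the fixed points of a Bott--Samelson variety agree modulo the simple roots in its word. These roots restrict to multiples of $e$. So $\psi-\dts$ is divisible by $e$, and we may replace $\psi$ by $\dts$.
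\end{proof}

In the second case $n^{-1}A_\omega$ is a divided difference operator. The dot relation becomes
\[ n^{-1}A_\omega\circ d_k=\frac{\rho_x(\alpha_{s_k})}{e}\,\dts, \]
where $s_k$ is the $k$th letter of the word. The fraction is a scalar.

\subsection{The general case}

From now on $\Bbbk$ has characteristic zero. We show that the correction terms are square roots of explicit morphisms in the Hecke category.

\begin{lem}\label{tensor}
The product $N_{x,x}(E)\otimes_\Lambda N_{x,x}(E')\to N_{x,x}(E*E')$ is split injective.
\end{lem}

\begin{proof}
The modules are graded free, so it suffices to prove injectivity after applying $\Bbbk\otimes_\Lambda-$. The resulting map is defined over $\mathbb Q$, so we may take $\Bbbk=\mathbb C$. By Verdier duality we may consider morphisms out of $\one$ instead of into it.

Soergel's structure theorem \cite{So} identifies $\mathbb C\otimes_R\HC$, with its grading forgotten, with a full subcategory of projectives in the principal block of category $\mathcal O$. Convolution with $E$ becomes an exact wall-crossing functor $\vartheta_E$. Killing the objects $\Theta_s*E''$ for $s\in I_x$ gives the corresponding projectives in parabolic category $\mathcal O$. The object $\one$ becomes the parabolic Verma module $Z$ induced from the trivial module.

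The enveloping algebra of the opposite nilradical is a Noetherian domain. Over it, $Z$ is free of rank one and $\vartheta_EZ$ is free. So $Z$ has simple socle, and every nonzero map $Z\to\vartheta_EZ$ is injective. Hence the evaluation map
\[ \Hom_{\mathcal O}(Z,\vartheta_EZ)\otimes Z\to\vartheta_EZ \]
is injective on the socle, and therefore injective. Now apply $\vartheta_{E'}$ and $\Hom_{\mathcal O}(Z,-)$.
\end{proof}

Fix a hyperplane $H$ whose reflection $\sigma$ lies in $\Gamma$. Fix $\alpha$, a lift $n$, and one side of $H$. All crossings of $H$ from that side have the same $e$. For two of them, $\omega=(x,\sigma x)$ and $\omega'=(y,\sigma y)$, let $\varphi$ be the map $\ev$ for a reduced word of $p(x,y)$.

\begin{prop}\label{sqrt}
For all such $\omega$ and $\omega'$, after localizing at the prime ideal $(\alpha)$,
\begin{equation}\label{square}
\eps_\omega\otimes\varphi\otimes\eps_{\omega'}\equiv-\chi(n^2)\,\frac{\alpha^2}{e\,\sigma(e)}\;\ev\otimes\varphi\otimes\ev\pmod\alpha.
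\end{equation}
These congruences determine the $\eps_\omega$ modulo $\alpha$, up to one common sign.
\end{prop}

\begin{proof}
By \eqref{Aformula}, $n^{-1}A_\omega=\sigma(e)^{-1}n^{-1}\br\ev-\alpha^{-1}\eps_\omega$. So the morphism
\[ u=(n^{-1}A_{\omega'})\,\br\varphi\,(n^{-1}A_\omega) \]
has components only at $y$ and $\sigma y$. By \eqref{mult}, its $y$-component is
\[ u_y=\alpha^{-2}\,\eps_\omega\otimes\varphi\otimes\eps_{\omega'}+\frac{\chi(n^2)}{e\,\sigma(e)}\,\ev\otimes\varphi\otimes\ev. \]
The other component anticommutes with $\alpha$, so $\alpha u+u\alpha=2\alpha\br{u_y}$. By Corollary \ref{local}, $\alpha\,e(x,y)\,u_y$ lies in $N_{x,y}$. As $x$ and $y$ are on the same side of $H$, the element $e(x,y)$ is prime to $\alpha$. Thus $\alpha^2u_y\equiv0$, which is \eqref{square}.

For uniqueness, we claim that $v\otimes v'\mapsto v\otimes\varphi\otimes v'$ is injective modulo $\alpha$. Let $\varphi'$ be the map $\ev$ for the reversed word, and put $\pi=\varphi'\otimes\varphi$. Composing $\pi$ with nested cups gives, up to sign, the product of the roots separating $B_x$ from $B_y$. None of these vanishes on $H$, so $\pi\not\equiv0$.

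By Lemma \ref{tensor}, the map $v'\mapsto\pi\otimes v'\otimes\pi$ is injective modulo $\alpha$. Hence so is $v'\mapsto\varphi\otimes v'\otimes\varphi'$. By Lemma \ref{tensor} again, so is $v\otimes v'\mapsto v\otimes\varphi\otimes v'\otimes\varphi'$. This proves the claim.

Thus \eqref{square} determines the tensor square of the vector $(\eps_\omega)_\omega$ in a free module over the domain $\Lambda/(\alpha)$. This determines the vector up to sign.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
In the localized spaces of Corollary \ref{local}, choose any $\tG$-equivariant family $A'_\omega$ of the form \eqref{Aformula} whose correction terms satisfy \eqref{square}. These conditions involve only the data listed in the theorem. Such a family exists, since the $A_\omega$ form one.

By Proposition \ref{sqrt}, $\eps'_\omega\equiv s(H)\eps_\omega$ modulo $\alpha$, for a $\Gamma$-invariant sign $s(H)$. We take $s(H)=1$ when the correction terms on $H$ are absent or all vanish modulo $\alpha$.

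Multiply the $z$-component of each localized morphism out of $c_x*E$ by the product of the $s(H)$ over the hyperplanes separating $x$ from $z$. This respects composition, and it fixes $\Lambda$, $\tG$ and the morphisms of $\HC$. It sends $A'_\omega$ to
\[ s(H)\,(A_\omega+n\eta_\omega),\qquad\eta_\omega\in N_{x,x}(\Theta_\omega). \]
The morphisms $A_\omega+n\eta_\omega$ are another equivariant choice of generators with leading coefficient $1$. So Theorem \ref{presentation} applies to the relations computed from the $A'_\omega$.
\end{proof}

\end{document}
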